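\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb,url,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{Z}^+}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qp}{\mathbb{Q}^+}
\newcommand{\one}{\mathbf{1}}

\title{An elementary proof of regularity along chains of lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

A system of equations is \emph{regular} if every finite coloring of the positive integers admits a monochromatic solution. Rado \cite{Rado} characterized the regular linear systems, and a central goal of arithmetic Ramsey theory is to do the same for homogeneous equations of higher degree. The best known test case is the question of Erd\H{o}s and Graham about $x^2+y^2=z^2$. For two colors it was settled by a SAT computation of Heule, Kullmann, and Marek \cite{HKM}, and new proofs were recently found by Leng \cite{Leng} and Wesley \cite{Wesley}. For any number of colors, Frantzikinakis, Klurman, and Moreira \cite{FKM} showed that two of the three variables can be given the same color.

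The general results that put all of the variables in one color require many variables. Chow, Lindqvist, and Prendiville \cite{CLP} proved Rado's criterion for diagonal equations in five squares, in eight cubes, and in about $d\log d$ powers of degree $d$. Keil \cite{Keil} treated translation invariant quadratic forms in $17$ variables. These arguments use the circle method, and each needs more than $2d$ variables for an equation of degree $d$.

In this note we prove regularity, for every number of colors, for a class of systems that can have far fewer variables. The hypothesis is geometric: a general solution should be reachable from a trivial one by moving along a sequence of lines. We begin with three consequences.

\begin{theorem}\label{ThmExamples}
Every finite coloring of $\N$ contains each of the following.
\begin{enumerate}[(i)]
\item For every $m\ge 2$, a set of $3m$ distinct integers of one color, forming $m$ triples that have the same sum of squares and the same sum of fourth powers. In particular,
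$$x_1^4+x_2^4+x_3^4=x_4^4+x_5^4+x_6^4$$
has a monochromatic solution in distinct integers.
\item Sixteen distinct integers of one color whose squares form a $4\times 4$ magic square, diagonals included.
\item For every even $n\ge 4$, an $n\times n$ integer matrix $M$ with $MM^T$ scalar, whose entries have $n^2$ distinct absolute values of one color.
\end{enumerate}
\end{theorem}

Part (iii) concerns a system of $n(n+1)/2-1$ quadratic equations in $n^2$ variables, so the sum of the degrees exceeds the number of variables. The next consequence combines one quadratic equation with arbitrarily many linear ones. We write $\one=(1,\dots,1)$.

\begin{theorem}\label{ThmQuadric}
Let $W\subseteq\Q^n$ be a subspace that contains $\one$ and lies in no hyperplane $x_i=x_j$ with $i\neq j$. Let $q$ be a nondegenerate quadratic form on $W$ with $q(\one)=0$, and suppose that $q$ vanishes on some two-dimensional subspace of $W$. Then every finite coloring of $\N$ admits a monochromatic $x\in W$ with distinct coordinates and $q(x)=0$.
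\end{theorem}

The subspace hypothesis can hold when $\dim W=4$. By Meyer's theorem \cite{Serre}, it is automatic when $\dim W\ge 7$ and $q$ has at least two positive and two negative eigenvalues.

We now state the general result. A \emph{chain} is a vector of polynomials
$$P=B_0+t_1B_1+t_2B_2+\dots+t_sB_s,\qquad B_0\in\Q^n,\quad B_j\in\Q[t_1,\dots,t_{j-1}]^n.$$
Thus the $j$-th step moves along a line whose direction may depend on all of the earlier steps. Every vector of multilinear polynomials is a chain. Let $P^{(j)}=B_0+t_1B_1+\dots+t_jB_j$, and let $I_j$ be the set of indices $i$ for which the polynomial $P^{(j)}_i$ is nonzero. Then $I_0\subseteq I_1\subseteq\dots\subseteq I_s$. We call the chain \emph{admissible} if the following conditions hold.
\begin{enumerate}[(a)]
\item The entries of $B_0$ lie in $\{-1,0,1\}$ and are not all zero, and $I_s=\{1,\dots,n\}$.
\item For each $j\ge1$ there is a nonzero $\gamma_j\in\Q(t_1,\dots,t_{j-1})$ with the following property: for every $i\in I_j\setminus I_{j-1}$ there is an $i'\in I_{j-1}$ such that $B_{j,i}=\pm\gamma_jP^{(j-1)}_{i'}$.
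\end{enumerate}
Condition (b) plays the role of Rado's columns condition. It is vacuous when all entries of $B_0$ are $\pm1$.

\begin{theorem}\label{ThmMain}
Let $P$ be an admissible chain and let $G\in\Q[t_1,\dots,t_s]$ be nonzero. For every finite coloring of $\N$ there are positive rationals $k,t_1,\dots,t_s$ such that $G(t)\neq0$ and
$$k|P_1(t)|,\ \dots,\ k|P_n(t)|$$
are positive integers of the same color. Moreover, $P_i(t)$ has the sign of $B_{0,i}$ for every $i\in I_0$.
\end{theorem}

This theorem falls short of the Erd\H{o}s--Graham question. A smooth conic contains no line, so we obtain nothing for $x^2+y^2=z^2$ or for $x^2+y^2=2z^2$. Some geometric hypothesis is needed, however. The next result shows that it is not enough to have many solutions close to $\one$.

\begin{theorem}\label{ThmCubic}
The equation $y^2z-yz^2=x^3-xz^2$ has solutions in positive integers with $x\ne z$ for which $x/z$ and $y/z$ are arbitrarily close to $1$, simultaneously in $\mathbb{R}$ and in any finite set of fields $\Q_p$. Nevertheless, there is a finite coloring of $\N$ in which every monochromatic solution has $x=y=z$.
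\end{theorem}

The only Ramsey-theoretic input to Theorem \ref{ThmMain} is Brauer's extension of van der Waerden's theorem \cite{Brauer}. We apply it once for each line, and we arrange that the set of good dilations stays multiplicatively large, so that the next application is possible. The proofs are in Section \ref{SectionProof}, apart from one polynomial identity that is checked in Section \ref{SectionComputations}.

\begin{remark}
The tools are known. Finding additive patterns in multiplicatively large sets is the theme of Bergelson \cite{Bergelson} and of Beiglb\"ock, Bergelson, Hindman, and Strauss \cite{BBHS}, and Lemma \ref{LemmaStep} is a variant of their results. Repeatedly passing to a piecewise syndetic intersection is also the mechanism of Moreira's proof \cite{Moreira} that $\{x,x+y,xy\}$ is regular. A single line through $\one$ gives regularity at once by van der Waerden's theorem. What we add is the iteration along lines with varying directions, together with the applications. One line through $\one$ does not suffice for the quartic equation in Theorem \ref{ThmExamples}(i): it would give two different triples with the same first three power sums, contradicting Newton's identities. The family of magic squares that we use is due to Euler (see \cite{Boyer}).
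\end{remark}

\section{Proof}\label{SectionProof}

We work in the multiplicative group $\Qp$ of positive rationals. A set $T\subseteq\Qp$ is \emph{thick} if for every finite $E\subset\Qp$ there is an $x$ with $xE\subseteq T$. Clearing denominators shows that $\N$ is thick. If $T$ is thick and $E$ is finite, then $\{x:xE\subseteq T\}$ is thick as well.

A set $A$ is \emph{piecewise syndetic} if there is a finite $F\subset\Qp$ such that
$$F^{-1}A=\{x: xf\in A\text{ for some }f\in F\}$$
is thick. Thick sets are piecewise syndetic, and so are dilates and supersets of piecewise syndetic sets. The following fact is standard \cite{Brown}.

\begin{lemma}\label{LemmaBrown}
If a piecewise syndetic set is split into finitely many parts, then one of the parts is piecewise syndetic.
\end{lemma}

\begin{proof}
It suffices to treat two parts. Suppose that $T=F^{-1}(A_1\cup A_2)$ is thick and that $A_1$ is not piecewise syndetic. Then there is a finite $E$ such that no dilate of $E$ lies in $F^{-1}A_1$. If $xE\subseteq T$, some element of $xE$ must therefore lie in $F^{-1}A_2$. Hence $(EF)^{-1}A_2$ contains the thick set $\{x:xE\subseteq T\}$.
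\end{proof}

We use Brauer's theorem in the following form. For all positive integers $r,M,h$ there is an $N$ such that every $r$-coloring of $[N]=\{1,\dots,N\}$ contains a monochromatic set
\begin{equation}\label{EqBrauer}
\{a+jd: |j|\le M\}\cup\{hd\}
\end{equation}
with $a,d\in\N$.

We also need a simple way to exclude finitely many ratios. Let $R$ be a finite subset of $\Qp\setminus\{1\}$. The graph on $\N$ that joins $a$ to $b$ when $b/a\in R$ has maximum degree at most $2|R|$. So it has a proper coloring with $2|R|+1$ colors, which we denote by $\psi_R$.

The next lemma carries out one step of the chain.

\begin{lemma}\label{LemmaStep}
Let $A\subseteq\Qp$ be piecewise syndetic, let $C\subset\Q$ and $Z\subset\Qp$ be finite, and let $\gamma\in\Qp$. Then there is a $t\in\Qp\setminus Z$ such that $1+ct>0$ for all $c\in C$ and the set
$$A'=\{k\in\Qp:\ k\gamma t\in A\text{ and }k(1+ct)\in A\text{ for all }c\in C\}$$
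is piecewise syndetic.
\end{lemma}

\begin{proof}
Choose $D\in\N$ such that $h=D\gamma$ and all the numbers $Dc$ are integers, and choose $M\in\N$ with $|Dc|\le M$ for all $c\in C$. Let $R=\{1+z/D:z\in Z\}$. Choose a finite $F$ such that $T=F^{-1}A$ is thick. Let $N$ be given by Brauer's theorem for $M$, $h$, and $r=|F|(2|R|+1)$.

The set $T'=\{x:x[N]\subseteq T\}$ is thick. Fix $x\in T'$. For each $m\in[N]$ pick $f_m\in F$ with $xmf_m\in A$, and give $m$ the color $(f_m,\psi_R(m))$. By Brauer's theorem there are $a,d\in[N]$ and $f\in F$ such that $\psi_R$ is constant on the set \eqref{EqBrauer}, and $xmf\in A$ for every $m$ in that set.

There are only finitely many possible triples $(a,d,f)$. By Lemma \ref{LemmaBrown}, a single triple works for all $x$ in some piecewise syndetic set $X\subseteq T'$. Put $t=Dd/a$. Then $1+ct=(a+Dcd)/a>0$ for $c\in C$. For $x\in X$ and $k=xaf$ we have
$$k(1+ct)=x(a+Dcd)f\in A,\qquad k\gamma t=x(hd)f\in A.$$
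So $A'$ contains the piecewise syndetic set $afX$. Finally, $\psi_R(a)=\psi_R(a+d)$. This means that $(a+d)/a=1+t/D$ is not in $R$, and so $t\notin Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Since $\N$ is thick, Lemma \ref{LemmaBrown} gives a piecewise syndetic color class $A\subseteq\N$. Let $H\in\Q[t_1,\dots,t_s]$ be the product of $G$, of a numerator and a denominator of each $\gamma_j$, and of all the polynomials $P^{(j)}_i$ with $0\le j\le s$ and $i\in I_j$. Then $H\ne0$.

We choose values $t_1,t_2,\dots\in\Qp$ one at a time. After $t_1,\dots,t_j$ have been substituted, we require the following.
\begin{enumerate}[(1)]
\item $H$ is still a nonzero polynomial in $t_{j+1},\dots,t_s$.
\item The set $A_j=\{k\in\Qp: k|P^{(j)}_i|\in A\text{ for all }i\in I_j\}$ is piecewise syndetic.
\item $P^{(j)}_i$ has the sign of $B_{0,i}$ for all $i\in I_0$.
\end{enumerate}
These hold for $j=0$, because $A_0=A$ by (a).

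Suppose that they hold for $j-1$. Let $u=P^{(j-1)}$ and $b=B_j$, which are now rational vectors. By (1), $u_i\neq0$ for $i\in I_{j-1}$, and $\gamma_j$ takes a well-defined nonzero value. Let $Z$ be the set of $t_j\in\Qp$ whose substitution would make $H$ vanish identically. It is finite by (1). Apply Lemma \ref{LemmaStep} to $A_{j-1}$, this set $Z$, and
$$C=\{b_i/u_i:i\in I_{j-1}\},\qquad \gamma=|\gamma_j|.$$
Let $t_j$ be the resulting value of $t$, and let $A'$ be the resulting piecewise syndetic set.

Property (1) holds for $j$ because $t_j\notin Z$, and (3) holds because $1+ct_j>0$ for $c\in C$. To prove (2), let $k\in A'$. If $i\in I_{j-1}$, then $k(1+t_jb_i/u_i)\in A_{j-1}$, and therefore
$$k|P^{(j)}_i|=k(1+t_jb_i/u_i)\,|u_i|\in A.$$
If $i\in I_j\setminus I_{j-1}$, then $u_i=0$, and (b) gives $b_i=\pm\gamma_ju_{i'}$ for some $i'\in I_{j-1}$. Since $k\gamma t_j\in A_{j-1}$, we have
$$k|P^{(j)}_i|=k\gamma t_j\,|u_{i'}|\in A.$$
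Thus $A_j\supseteq A'$, and the induction is complete. For $j=s$, property (1) gives $G(t)\neq0$, and any $k\in A_s$ has the required property.
\end{proof}

We will apply Theorem \ref{ThmMain} with
\begin{equation}\label{EqDistinct}
G=\prod_{i<i'}(P_i^2-P_{i'}^2).
\end{equation}
This is allowed whenever no two of the polynomials $P_i$ agree up to sign, and it makes the integers $k|P_i(t)|$ distinct. All of our equations are homogeneous, so multiplying by $k$ preserves solutions.

\begin{proof}[Proof of Theorem \ref{ThmQuadric}]
Let $\beta(x,y)=q(x+y)-q(x)-q(y)$. The hypotheses force $\dim W\ge4$, so the cone $q=0$ is irreducible and lies in no hyperplane of $W$. It has a nonzero rational point, so its rational points are Zariski dense. We can therefore choose $w\in W$ with $q(w)=0$, with distinct coordinates, and with $\beta(\one,w)\neq0$. Rescale $w$ so that $\beta(\one,w)=1$.

The vectors $\one$ and $w$ span a hyperbolic plane. Since $q$ has Witt index at least $2$, Witt's cancellation theorem shows that the orthogonal complement of this plane is isotropic. So the complement contains $e,f$ with $q(e)=q(f)=0$ and $\beta(e,f)=1$. Put
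$$P=\one+t_1e+t_2(f-t_1w).$$
This is an admissible chain with values in $W$, and
$$q(P)=-t_1t_2\,\beta(\one,w)+t_1t_2\,\beta(e,f)=0.$$
Each $P_i$ has constant term $1$, and the coefficients of $t_1t_2$ in the $P_i$ are distinct. Hence \eqref{EqDistinct} is nonzero. Theorem \ref{ThmMain} gives a solution $kP(t)$ whose coordinates are distinct positive integers of one color.
\end{proof}

The magic squares in Theorem \ref{ThmExamples} come from the matrix
\begin{equation}\label{EqEuler}
E=\begin{pmatrix}
ap+q+cr & ar-s-cp & -as-r+cq & aq-p+cs\\
-aq+p+cs & as+r+cq & ar-s+cp & ap+q-cr\\
ar+s-cp & -ap+q-cr & aq+p+cs & as-r-cq\\
-as+r-cq & -aq-p+cs & -ap+q+cr & ar+s+cp
\end{pmatrix},
\end{equation}
where $a,c,p,q,r,s$ are variables. We prove the following lemma in Section \ref{SectionComputations}.

\begin{lemma}\label{LemmaEuler}
Substitute into \eqref{EqEuler} the polynomials
\begin{gather*}
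p=1,\qquad q=1+t_1,\qquad r=(1+t_1)(1+t_2),\qquad s=-(1+t_2),\\
a=-t_3(ps+qr),\qquad c=t_3(pq+rs).
\end{gather*}
Then the squares of the entries of $E$ form a magic square, and no two entries of $E$ agree up to sign as polynomials in $t_1,t_2,t_3$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{ThmExamples}]
(i) Let $\omega$ be a primitive cube root of unity and let $\theta=1+2\omega$, so that $\theta^2=-3$. For $1\le j\le m$, define $u_j,v_j\in\Q[t_1,\dots,t_{m+1}]$ by
$$u_j+v_j\omega=(1+t_1\theta)\prod_{l=1}^m(1+\varepsilon_{jl}t_{l+1}\theta),$$
where $\varepsilon_{jl}=-1$ if $l=j$ and $\varepsilon_{jl}=1$ otherwise. Taking norms, we see that
$$u_j^2-u_jv_j+v_j^2=\prod_{l=1}^{m+1}(1+3t_l^2)$$
does not depend on $j$. The identities
\begin{align*}
u^2+v^2+(u-v)^2&=2(u^2-uv+v^2),\\
u^4+v^4+(u-v)^4&=2(u^2-uv+v^2)^2
\end{align*}
now show that the $m$ triples $(u_j,v_j,u_j-v_j)$ have equal sums of squares and equal sums of fourth powers.

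Let $P$ consist of these $3m$ polynomials. They are multilinear, so $P$ is a chain. Up to terms of degree at least two, the $j$-th triple is
$$(1+\sigma_j,\ 2\sigma_j,\ 1-\sigma_j),\qquad \sigma_j=t_1+\sum_{l=1}^m\varepsilon_{jl}t_{l+1}.$$
So $B_0$ repeats $(1,0,1)$ and $B_1$ repeats $(1,2,-1)$. The chain is admissible with $\gamma_1=2$, because $I_1$ already contains every index. The linear forms $\sigma_j$ are nonzero and pairwise distinct up to sign, so \eqref{EqDistinct} is nonzero. Now apply Theorem \ref{ThmMain}.

(ii) Let $P$ consist of the sixteen entries of $E$, with the substitution in Lemma \ref{LemmaEuler}. Each entry has degree at most one in $t_3$. At $t_3=0$ it is one of $\pm p,\pm q,\pm r,\pm s$, and hence it is multilinear in $t_1,t_2$ with constant term $\pm1$. So $P$ is an admissible chain, and the claim follows from Lemma \ref{LemmaEuler} and Theorem \ref{ThmMain}.

(iii) Let $J_1,\dots,J_s$ be all of the skew-symmetric $n\times n$ signed permutation matrices. They correspond to the oriented perfect matchings of $\{1,\dots,n\}$, which exist because $n$ is even. Put
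$$P=(I+t_1J_1)(I+t_2J_2)\cdots(I+t_sJ_s).$$
Since $J_j^T=-J_j$ and $J_jJ_j^T=I$, we have $PP^T=\prod_j(1+t_j^2)\,I$. Regard $P$ as a vector with $n^2$ entries. It is a chain with $B_0=I$ and $B_j=P^{(j-1)}J_j$. Every entry of $B_j$ is plus or minus an entry of $P^{(j-1)}$, so (b) holds with $\gamma_j=1$.

It remains to show that the entries of $P$ are nonzero and pairwise distinct up to sign. The map
$$t\mapsto \prod_j(1+t_j^2)^{-1/2}\,P(t)$$
sends $\mathbb{R}^s$ to $SO(n)$, and its partial derivatives at $0$ are the $J_j$. Reversing one edge $\{a,b\}$ of an oriented matching changes the corresponding matrix by $\pm2(e_ae_b^T-e_be_a^T)$. So the $J_j$ span the skew-symmetric matrices, and the image of the map contains a neighborhood of $I$ in $SO(n)$. Since $SO(n)$ is a connected real analytic manifold, any linear relation among the entries of $P$ holds on all of $SO(n)$.

Given two different positions in the matrix, there is a signed permutation matrix of determinant $1$ that is nonzero in the first position and zero in the second. This uses $n\ge3$. It rules out all relations of the form $P_{ab}=0$ or $P_{ab}=\pm P_{cd}$ with $(a,b)\ne(c,d)$. Thus $P$ is admissible and \eqref{EqDistinct} is nonzero. Apply Theorem \ref{ThmMain} and take $M=kP(t)$.
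\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmCubic}]
The substitution $X=x/z$, $Y=-y/z$ turns the equation into the elliptic curve
$$Y^2+Y=X^3-X$$
of conductor $37$. Its group of rational points is infinite cyclic, generated by $S=(0,0)$ \cite{Cremona}. The solution $(1,1,1)$ corresponds to $(1,-1)=-2S$.

The groups of real and $p$-adic points are compact. So there are arbitrarily large $N$ for which $NS$ is as close as we wish to the identity, in $\mathbb{R}$ and in any given finite set of fields $\Q_p$. The points $(N-2)S$ then prove the first assertion.

Let $W_n\in\mathbb{Z}$ be the value at $S$ of the $n$-th division polynomial. The multiplication formula \cite[Exercise 3.7]{SilvermanBook} gives
\begin{equation}\label{EqDivision}
X(\pm nS)=-\frac{W_{n-1}W_{n+1}}{W_n^2}\qquad(n\ge1).
\end{equation}
The point $S$ is nonsingular modulo every prime, so $W_n^2$ is the denominator of $X(nS)$ in lowest terms. Silverman's primitive divisor theorem \cite{Silverman} says that for all sufficiently large $n$ this denominator has a prime factor that divides none of the earlier denominators. Thus there is an $n_0\ge2$ such that, for each $n\ge n_0$, some prime $\ell_n$ divides $W_{n+1}$ and none of $W_1,\dots,W_n$.

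By \eqref{EqDivision}, the prime $\ell_n$ occurs in $X(nS)$ with nonzero exponent, and it does not occur in $X(n'S)$ for $2\le n'<n$. Define a homomorphism $f$ from $\Qp$ to the unit circle as follows. Set $f=1$ at all primes other than the $\ell_n$. Then choose $f(\ell_{n_0}),f(\ell_{n_0+1}),\dots$ in turn so that
$$f(|X(nS)|)=-1\qquad\text{for all }n\ge n_0.$$

Split the circle into three equal arcs. Let $R=\{|X(nS)|:2\le n<n_0\}\setminus\{1\}$. Color $m\in\N$ by the pair consisting of $\psi_R(m)$ and the arc containing $f(m)$.

Let $(x,y,z)$ be a monochromatic solution. Since $x>0$, we have $x/z=X(nS)$ for some $n\ge2$. The values $f(x)$ and $f(z)$ lie in one arc, so $f(x/z)\neq-1$, and hence $n<n_0$. Also $\psi_R(x)=\psi_R(z)$, so $x/z\notin R$. Therefore $x=z$. The equation now reads $y^2z=yz^2$, and so $y=z$.
\end{proof}

\section{Computational details}\label{SectionComputations}

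It remains to prove Lemma \ref{LemmaEuler}. The calculation can be done by hand.

\begin{proof}[Proof of Lemma \ref{LemmaEuler}]
Each entry of \eqref{EqEuler} has the form $a\lambda+\mu+c\nu$ with $\lambda,\mu,\nu\in\{\pm p,\pm q,\pm r,\pm s\}$. Along any row, column, or diagonal, each of $\lambda,\mu,\nu$ runs once through $p,q,r,s$, up to sign. So the sum of the squares of the four entries is
$$\Sigma+2a\sum\lambda\mu+2c\sum\mu\nu+2ac\sum\lambda\nu,\qquad \Sigma=(a^2+1+c^2)(p^2+q^2+r^2+s^2).$$

In each row and each column, the terms of the three sums cancel in pairs. For example, in the first row the sums are
$$pq-rs+sr-qp,\qquad qr+sp-rq-ps,\qquad pr-rp-sq+qs.$$
So every row and column has sum of squares $\Sigma$.

For the two diagonals the sum of squares is
$$\Sigma\pm4\big(a(pq+rs)+c(ps+qr)\big)+4ac(pr+qs),$$
with the plus sign for the main diagonal. Our substitution gives $pr+qs=0$ and $a(pq+rs)+c(ps+qr)=0$. Hence both diagonal sums equal $\Sigma$.

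Finally, take $(t_1,t_2,t_3)=(-\tfrac13,-\tfrac12,\tfrac{18}5)$. Then $(p,q,r,s)=(1,\tfrac23,\tfrac13,-\tfrac12)$ and $(a,c)=(1,\tfrac95)$, and
$$30E=\begin{pmatrix}
68&-29&41&-37\\
-17&31&79&32\\
-59&-28&23&-61\\
-11&-77&8&49
\end{pmatrix}.$$
The squares of these entries form Euler's magic square, with sum $8515$. Their sixteen absolute values are distinct, so no two entries of $E$ agree up to sign as polynomials.
\end{proof}

\end{document}
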